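# Sharp compression of Thompson's groups F, T and V

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the best compression of a Lipschitz map from each of Thompson's groups into $L_p$, $1\le p<\infty$. In Hilbert space it is $\sqrt r$ for $F$ and $T$, and $\sqrt{r/\log r}$ for $V$. We deduce that $V$ has no bi-Lipschitz embedding in $L_1$ and no coarse embedding in $F$ or $T$. We also prove that every finitely generated diagram group has property B. These results answer two questions of Arzhantseva, Guba and Sapir.

## 1. Introduction

Let $G$ be a finitely generated group with word metric $d(g,h)=|g^{-1}h|$, and let $X$ be a Banach space. The *compression* of $f\colon G\to X$ is
$$\rho_f(r)=\inf\{\|f(g)-f(h)\| : d(g,h)\ge r\}.$$
We call $\phi$ the *optimal compression* of $G$ in $X$ if there are $c,C>0$ such that:

- every 1-Lipschitz $f\colon G\to X$ has $\rho_f(r)\le C\phi(r)$ for all $r\ge2$;
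- some 1-Lipschitz $f\colon G\to X$ has $\rho_f(r)\ge c\phi(r)$ for all $r\ge2$.

### Previous results

Arzhantseva, Guba and Sapir [AGS, Theorem 1.3] proved that the Hilbert compression exponent of $F$ is $1/2$. They showed that compression $\sqrt r$ is attained and that $O(\sqrt r\log r)$ is an upper bound. This gap is also recorded in [ADS], and I know of no later improvement.

Question 1.4 of [AGS] asks whether some Lipschitz map has $\rho_f(r)/\sqrt r\to\infty$. By [GK], this would imply that $F$ has property A. The recent proof that $F$ is nonamenable [O, KL] excludes *equivariant* maps of this kind, by [CTV]. That argument does not apply to general maps.

For $T$ and $V$, Farley's cocycle [Fa] and the word length estimates of [BCST, Bi] give Hilbert embeddings with compression $\sqrt r$ and $\sqrt{r/\log r}$, respectively. The upper bound inherited from $F$ is again $\sqrt r\log r$.

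A finitely generated diagram group has *property B* if word length is comparable to the number of cells in the reduced diagram. Question 1.6 of [AGS] asks whether this always holds. It was known for $F$ [Bu], for $\mathbb Z\wr\mathbb Z$ and a universal diagram group [AGS], for further examples in [Ge], and for finitely generated closed subgroups of $F$ [GoS].

### New results

**Theorem 1.** Let $1\le p<\infty$ and $q=\min\{p,2\}$.

(a) The optimal compression of $F$ and of $T$ in $L_p$ is $r^{1/q}$.

(b) The optimal compression of $V$ in $L_p$ is $(r/\log r)^{1/q}$.

The upper bound in (a) holds for every finitely generated group containing $F$. The upper bound in (b) holds for every finitely generated group containing $V$.

Thus Question 1.4 of [AGS] has a negative answer. For $V$, the Hilbert compression exponent $1/2$ is not attained.

**Corollary 2.**

(a) The least distortion of an embedding in $L_p$ of the ball of radius $r$ in $F$, $T$ or $V$ is of order $r/\phi(r)$, where $\phi$ is given by Theorem 1. In particular, the Euclidean distortion is of order $\sqrt r$ for $F$ and $T$, and $\sqrt{r\log r}$ for $V$. The $L_1$ distortion for $V$ is of order $\log r$.

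(b) The group $V$ has no coarse embedding in $F$, in $T$, or in any finitely generated diagram group. In particular, $V$ is not quasi-isometric to $F$ or to $T$.

The upper bound for $F$ extends to all Banach spaces. With independent random signs $\varepsilon_i$, put
$$\tau_n(X)=\sup\Big\{\mathbb E\Big\|\sum_{i=1}^n\varepsilon_iy_i\Big\| : y_i\in X,\ \|y_i\|\le1\Big\}.$$

**Theorem 3.** Let $G$ be a finitely generated group containing $F$. There is $C$ such that $\rho_f(r)\le C\tau_r(X)$ for every Banach space $X$, every 1-Lipschitz $f\colon G\to X$ and every integer $r\ge1$. In particular, $\rho_f(r)=O(r^{1/q})$ if $X$ has Rademacher type $q$.

Finally, Question 1.6 of [AGS] has a positive answer.

**Theorem 4.** Every finitely generated diagram group $\mathcal D(\mathcal P,w)$ has property B.

By the construction proving [AGS, Theorems 1.5 and 1.13], every finitely generated diagram group therefore has an equivariant Lipschitz map to Hilbert space with compression at least $c\sqrt r$. By Theorem 1, this is optimal whenever the group contains $F$.

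We do not decide whether Thompson's groups have property A.

### Method

The logarithm in [AGS] arises because the edges of their $n$-dimensional cube have length about $\log n$. We use a similar cube, but route its edges along a common binary tree and count each tree edge only once. This is modelled on lamplighter groups; compare [PR, NP].

For $V$ we replace the cube by the symmetric group on $n$ points. A spectral estimate shows that Lipschitz maps to Hilbert space still fluctuate by only $O(\sqrt n)$, although typical distances are now of order $n\log n$.

## 2. Conventions and the known embeddings

We write $L_p=L_p[0,1]$. The constants $c,C>0$ may change from line to line. They may depend on $p$ and on the groups and their generating sets, but not on the map or the scale.

The group $V$ consists of the homeomorphisms of $\{0,1\}^{\mathbb N}$ of the form $u_i\omega\mapsto v_i\omega$, where $(u_i)$ and $(v_i)$ are finite complete prefix codes. The subgroups $F\le T\le V$ consist of the elements preserving the lexicographic order and the cyclic order, respectively. Products are compositions of maps.

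Say that $g$ *carries* the word $u$ to the word $v$ if $g(u\omega)=v\omega$ for all $\omega$. Let $N(g)$ be the number of words that $g$ does not carry to any word. This is the number of carets in either tree of the reduced tree pair of $g$, so $N(g)=N(g^{-1})$. We use the following published estimates:
$$cN(g)\le|g|\le CN(g)\quad\text{in }F\text{ and in }T,\tag{2.1}$$
$$cN(g)\le |g|\le CN(g)\log(N(g)+1)\quad\text{in }V.\tag{2.2}$$
See [Bu, BCS, BCST] for (2.1) and [Bi, Theorem 3.8] for (2.2).

We recall Farley's cocycle. Put $\iota_u(\omega)=u\omega$ and $A=\{\iota_u:u\text{ a finite word}\}$. The group $V$ acts by composition on the countable set of all maps $g\iota_u$, and $|gA\setminus A|=N(g)$. Hence $\beta(g)=\mathbf 1_{gA}-\mathbf 1_A$ satisfies
$$\|\beta(g)-\beta(h)\|_{\ell_q}^q=2N(g^{-1}h).\tag{2.3}$$
For $q=\min\{p,2\}$, the space $\ell_q$ embeds isometrically in $L_p$. By (2.1) and (2.2), $\beta$ is Lipschitz. Its compression is at least $cr^{1/q}$ on $F$ and $T$, and at least $c(r/\log r)^{1/q}$ on $V$. This gives the lower bounds in Theorem 1.

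## 3. Cubes

In Sections 3 and 4, fix $2\le p<\infty$. For a finite set $Q$ and $\varphi\colon Q\to L_p$, use the uniform measure on $Q$ to define
$$\|\varphi\|_Q=\big(\mathbb E_{g\in Q}\|\varphi(g)\|_p^p\big)^{1/p},\qquad \operatorname{osc}(\varphi;Q)=\|\varphi-\mathbb E_Q\varphi\|_Q.$$

Let $o$ be the word $01$. Define $s_0,s_1\in F$ by the prefix replacements
$$s_0:(00,01,10,11)\mapsto(00,010,011,1),\qquad s_1:(000,001,01,1)\mapsto(00,010,011,1).$$
Then $s_i$ carries $o$ to $oi$. So for a binary word $v=v_1\cdots v_k$, the element $t_v=s_{v_1}\cdots s_{v_k}$ carries $o$ to $ov$.

For $a\in V$, let $a_{[v]}$ send $ov\omega$ to $ov\,a(\omega)$ and fix all other points. Then
$$a_{[v]}=t_v\,a_{[\emptyset]}\,t_v^{-1},\tag{3.1}$$
and $a_{[v]}\in F$ if $a\in F$.

Let $G$ be $F$ or $V$, and let $\Lambda\subset G$ be finite and nonempty. Fix $h\ge0$ and $n=2^h$. The binary words of length at most $h$ form a tree with $n$ leaves. Write $v^-$ for the parent of $v$. Put
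$$\Omega=\Lambda^{\{0,1\}^h},\qquad \gamma(x)=\prod_{|\ell|=h}(x_\ell)_{[\ell]},\qquad Q(\Lambda,h)=\gamma(\Omega).$$
The factors have disjoint supports, so they commute and $\gamma$ is injective.

Let $f$ be a 1-Lipschitz map from $G$ to a Banach space. For $|v|\le h$ and $x\in\Omega$, set
$$\Phi_v(x)=f(\gamma(x)t_v).$$
There is a constant $D=D(\Lambda)$, independent of $h$, with the following two properties.

- **(H1)** $\|\Phi_v(x)-\Phi_{v^-}(x)\|\le D$ for all $v\ne\emptyset$ and all $x$.
- **(H2)** $\|\Phi_\ell(x)-\Phi_\ell(x')\|\le D$ whenever $x,x'$ differ only at the leaf $\ell$.

Indeed, (H1) holds because $t_{vi}=t_vs_i$. For (H2), identity (3.1) gives
$$(\gamma(x)t_\ell)^{-1}\gamma(x')t_\ell=(x_\ell^{-1}x'_\ell)_{[\emptyset]},$$
which lies in a fixed finite set.

**Proposition 5.** Every 1-Lipschitz $f\colon G\to L_p$ satisfies
$$\operatorname{osc}(f;Q(\Lambda,h))\le C(p,\Lambda)\,2^{h/2}.$$

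*Proof.* Order the leaves lexicographically. Let $E_j$ be conditional expectation given the first $j$ coordinates of $x$. If the leaves below $v$ have numbers $i+1,\dots,j$, put $M_v=E_j-E_i$. For $|v|<h$ we have $M_v=M_{v0}+M_{v1}$, so
$$M_v\Phi_v=\sum_{e\in\{0,1\}}\big(M_{ve}\Phi_{ve}+M_{ve}(\Phi_v-\Phi_{ve})\big).$$
Iterating from the root gives
$$\Phi_\emptyset-\mathbb E\Phi_\emptyset=\sum_{|\ell|=h}M_\ell\Phi_\ell+\sum_{k=1}^h\ \sum_{|v|=k}M_v(\Phi_{v^-}-\Phi_v).\tag{3.2}$$
By (H2), $\|M_\ell\Phi_\ell\|_\Omega\le D$. By (H1), $\|M_v(\Phi_{v^-}-\Phi_v)\|_\Omega\le2D$.

The first sum in (3.2), and the inner sum for each fixed $k$, are sums of martingale differences. For $p\ge 2$, Burkholder's square function inequality [Bk] and Minkowski's inequality give
$$\Big\|\sum d_i\Big\|_p\le B_p\Big(\sum\|d_i\|_p^2\Big)^{1/2}$$
for scalar martingale differences $d_i$. For $p=2$ this is just orthogonality. Applying it on $\Omega\times[0,1]$, we get
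$$\|\Phi_\emptyset-\mathbb E\Phi_\emptyset\|_\Omega\le B_pD\Big(2^{h/2}+2\sum_{k=1}^h2^{k/2}\Big)\le8B_pD\,2^{h/2}.$$
Since $\Phi_\emptyset=f\circ\gamma$, this is the claim. ∎

## 4. Symmetric groups

Let $\Sigma$ be an alphabet of size $b\ge8$. Let $j\ge2$, $n=b^j$ and $S=\operatorname{Sym}(\Sigma^j)$. A *block* is a set $u\Sigma$ with $u\in\Sigma^{j-1}$. Consider three subgroups of $S$.

- $H$ consists of the maps $uy\mapsto\pi(u)y$, where $\pi\in\operatorname{Sym}(\Sigma^{j-1})$.
- $B$ consists of the permutations preserving every block.
- $K$ is generated by the set $\mathcal M$ of transpositions exchanging $wyz$ and $wzy$, where $w\in\Sigma^{j-2}$ and $y\ne z$ lie in $\Sigma$.

The group $W=BH$ is the full stabilizer of the partition into blocks. The transpositions in $\mathcal M$ are pairwise disjoint, and $|\mathcal M|=n(b-1)/(2b)$. Each of them joins two different blocks. Two blocks are joined by at most one of them, and each block meets $b-1$ of them.

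In a representation of $S$, write $P_A$ for the averaging operator of a subgroup $A$. It is essential that the constant in the next lemma depends on neither $b$ nor $j$.

**Lemma 6.** In a finite-dimensional unitary representation of $S$ with no nonzero invariant vector, every $W$-invariant vector $\xi$ satisfies
$$\|\xi-P_K\xi\|\ge\tfrac14\|\xi\|.$$

*Proof.* By orthogonal decomposition, we may assume that the representation is irreducible and nontrivial and that $\|\xi\|=1$. For a transposition $t$, let $\Pi_t=(1-t)/2$, an orthogonal projection. The sum $Z=\sum_t\Pi_t$ over all transpositions is central, so it acts as a scalar $z>0$.

*Step 1: two facts about $z$.* Write
$$Z^2=Z+Z_{\rm ov}+Z_{\rm dis}.$$
Here $Z_{\rm ov}$ and $Z_{\rm dis}$ are the sums of $\Pi_t\Pi_{t'}$ over ordered pairs of distinct overlapping transpositions and of disjoint transpositions, respectively. Every term of $Z_{\rm dis}$ is an orthogonal projection.

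For a three-point set $I$, let $Z_I$ be the sum of the three $\Pi_t$ with $t$ supported in $I$. On the irreducible representations of $\operatorname{Sym}(I)$ it acts as $0$, $3/2$ or $3$. Therefore
$$Z_{\rm ov}=\sum_I(Z_I^2-Z_I)\ge\frac12\sum_IZ_I=\frac{n-2}2Z.$$
It follows that
$$z\ge n/2,\qquad Z_{\rm dis}\le z^2.\tag{4.1}$$
The first inequality is the random transposition gap of [DS]. The reduction to three points follows [Ca].

*Step 2: the first moment.* Put $Y=\sum_{t\in\mathcal M}\Pi_t$ and $\mu=\langle Y\xi,\xi\rangle$. Call a transposition *crossing* if it joins different blocks. If $t$ is not crossing, then $t\in W$ and $\Pi_t\xi=0$. The group $W$ acts transitively by conjugation on the $n(n-b)/2$ crossing transpositions, so $\langle\Pi_t\xi,\xi\rangle$ is the same for all of them. Hence
$$\mu=\frac{|\mathcal M|}{n(n-b)/2}\,z=\frac{b-1}{b(n-b)}\,z\ge\frac z{2n}\ge\frac14.\tag{4.2}$$

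*Step 3: the second moment.* Two distinct elements of $\mathcal M$ together meet three or four blocks. The ordered pairs of disjoint crossing transpositions that meet exactly three blocks form one $W$-orbit, and so do those that meet four. The counts are as follows.

| Blocks met | Size of the orbit | Pairs from $\mathcal M$ |
|---|---|---|
| 3 | $n(b-1)(n-b)(n-2b)$ | $(n/b)(b-1)(b-2)$ |
| 4 | $n(n-b)(n-2b)(n-3b)/4$ | at most $n^2/4$ |

Since $n\ge8b$, pairs from $\mathcal M$ make up a proportion at most $3/n^2$ of each orbit. The quantity $\langle\Pi_t\Pi_{t'}\xi,\xi\rangle$ is constant on each orbit and nonnegative for all disjoint pairs. By (4.1) and (4.2),
$$\|Y\xi\|^2\le\mu+\frac3{n^2}\langle Z_{\rm dis}\xi,\xi\rangle\le\mu+\frac{3z^2}{n^2}\le4\mu^2+12\mu^2=16\mu^2.$$
Finally, $YP_K=0$, so
$$\mu=\langle Y\xi,\xi-P_K\xi\rangle\le4\mu\,\|\xi-P_K\xi\|.\qquad∎$$

Now let $S$ act on functions by right translation, so that $P_A\varphi(\sigma)=\mathbb E_{a\in A}\varphi(\sigma a)$.

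**Lemma 7.** There is $\kappa\geq 1$, depending only on $p$, such that every $\varphi\colon S\to L_p$ satisfies
$$\operatorname{osc}(\varphi;S)\le\kappa\big(\|\varphi-P_H\varphi\|_S+\|\varphi-P_B\varphi\|_S+\|\varphi-P_K\varphi\|_S\big).$$

*Proof.* Put $R=P_KP_W=P_KP_BP_H$ and $\lambda=\sqrt{15}/4$. By Lemma 6, $R-P_S$ has norm at most $\lambda$ on $L_2(S)$. So $R^m-P_S=(R-P_S)^m$ has norm at most $\lambda^m$ on $L_2(S)$. It has norm at most $2$ on $L_\infty(S)$.

By the Riesz–Thorin theorem, its norm on $L_p(S)$ is at most $2\lambda^{2m/p}$. Choose $m=m(p)$ making this at most $1/2$. By Fubini's theorem the same bound holds for $L_p$-valued functions. Since
$$\varphi-P_S\varphi=(\varphi-R^m\varphi)+(R^m-P_S)(\varphi-P_S\varphi),$$
we obtain $\operatorname{osc}(\varphi;S)\le2\|\varphi-R^m\varphi\|_S$. Telescoping over the $3m$ contractions that make up $R^m$ proves the lemma with $\kappa=2m$. ∎

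Fix $b=2^k\ge\max\{8,4\kappa^2\}$ and take $\Sigma=\{0,1\}^k$. For $j\ge1$, let $S_j\le V$ be the copy of $\operatorname{Sym}(\Sigma^j)$ that acts by $ou\omega\mapsto o\,\sigma(u)\,\omega$ and fixes all other points.

**Proposition 8.** Every 1-Lipschitz $f\colon V\to L_p$ satisfies $\operatorname{osc}(f;S_j)\le Cb^{j/2}$ for all $j\geq 1$.

*Proof.* Let $a_j$ be the supremum of $\operatorname{osc}(f;S_j)$ over all such $f$. It is at most the diameter of $S_j$, so it is finite.

Let $j\ge2$. Viewed inside $V$, the subgroup $H$ of $S_j$ is exactly $S_{j-1}$. Each of $B$ and $K$ has the form $Q(\Lambda,k(j-2))$. Here $\Lambda\le V$ is a finite group of permutations of the prefixes of length $2k$, and it does not depend on $j$.

For any subgroup $A\le S_j$,
$$\|f-P_Af\|_{S_j}^p=\mathbb E_{\sigma\in S_j}\operatorname{osc}(f(\sigma\,\cdot);A)^p.$$
Each map $f(\sigma\,\cdot)$ is 1-Lipschitz, because $d$ is left invariant. So the $H$-term in Lemma 7 is at most $a_{j-1}$. By Proposition 5, the other two terms are at most $C(p,b)\,b^{j/2}$. Thus
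$$a_j\le\kappa a_{j-1}+Cb^{j/2}.$$
Since $\kappa\le\sqrt b/2$, this gives
$$b^{-j/2}a_j\le\tfrac12\,b^{-(j-1)/2}a_{j-1}+C.$$
Hence $b^{-j/2}a_j$ is bounded. ∎

## 5. Proofs of Theorem 1 and Corollary 2

We use two families of *test sets*.

- In $F$, fix $a\ne1$ and take $Q=Q(\{1,a\},h)$ with $h\ge 1$. Put $n=2^h$, so that $|Q|=2^n$.
- In $V$, take $Q=S_j$. Put $n=b^j$, so that $|Q|=n!$. When $p<2$, use the value of $b$ chosen for $p=2$.

In both cases $N(g)\le Cn$ on $Q$. By (2.1) and (2.2), $Q$ lies in the ball of radius $C\log|Q|$ about the identity.

**Proof of Theorem 1.** The lower bounds were given in Section 2. Let $G$ be a finitely generated group containing $F$, respectively $V$. Let $f\colon G\to L_p$ be 1-Lipschitz. We claim that each test set contains $g,g'$ with
$$d_G(g,g')\ge c\log|Q|,\qquad\|f(g)-f(g')\|\le Cn^{1/q}.\tag{5.1}$$

Balls in $G$ grow at most exponentially. So for small enough $c$, at least half of all ordered pairs in $Q$ satisfy the first inequality.

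Suppose $p\ge2$. The restriction of $f$ to $F$, respectively $V$, is $C$-Lipschitz. For independent uniform $g,g'\in Q$, Propositions 5 and 8 give
$$\mathbb E\|f(g)-f(g')\|\le2\operatorname{osc}(f;Q)\le C\sqrt n.$$
This proves (5.1) in this case.

Suppose $1\le p<2$. By Schoenberg's theorem [Sc], there is $J\colon L_p\to L_2$ with $\|Jy-Jy'\|_2=\|y-y'\|_p^{p/2}$. The map $J\circ f$ is 1-Lipschitz, since it suffices to check this on edges of the Cayley graph. Applying the case $p=2$ to $J\circ f$ gives (5.1).

Now, given $r\ge2$, take the smallest test set with $c\log|Q|\ge r$. The admissible values of $n$ form a geometric progression. Hence $n\le Cr$ for the test sets in $F$, and $n\le Cr/\log r$ for those in $V$. The upper bounds follow from (5.1). ∎

**Proof of Corollary 2.** (a) The map $\beta$ of (2.3) gives the upper bounds on distortion.

For the lower bounds we may assume that $r$ is a large integer. Suppose that $f$ is defined on the ball of radius $r$, that $f(1)=0$, and that
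$$d(g,g')/L\le\|f(g)-f(g')\|\le d(g,g').$$
Multiply $f(g)$ by $\min\{1,2-2|g|/r\}$ and extend by zero. The result is 3-Lipschitz on the whole group and agrees with $f$ on the ball of radius $r/2$.

Apply (5.1) to a test set inside that smaller ball with $\log|Q|$ comparable to $r$. We get two points at distance at least $cr$ whose images are within $C\phi(r)$. Hence $L\ge cr/\phi(r)$.

(b) Let $G$ be one of the target groups. It has a Lipschitz map $f$ to Hilbert space with $\|f(g)-f(g')\|\ge c\sqrt{d(g,g')}$. For $F$ and $T$ this is (2.3). For diagram groups it follows from Theorem 4, proved independently in Section 7, together with the map in [AGS, proof of Theorem 1.5], whose squared distances equal the diagram distances.

A coarse embedding $e\colon V\to G$ is Lipschitz and has fibres of bounded size. So for large $n=b^j$, counting as above shows that at least half of the pairs in $S_j$ have $e$-images at distance at least $cn\log n$. With $p=2$ this gives
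$$\operatorname{osc}(f\circ e;S_j)\ge c\sqrt{n\log n},$$
contradicting Proposition 8. ∎

## 6. Arbitrary Banach spaces

Martingale estimates are not controlled by Rademacher type. Following the idea of Ivanisvili, van Handel and Volberg [IVV], we differentiate along a random perturbation instead. Our perturbation is correlated according to the tree. Write $\tau_n=\tau_n(X)$.

**Lemma 9.** Let $\sigma_1,\dots,\sigma_m$ be independent copies of a symmetric random variable $\sigma$ with $\mathbb E|\sigma|^3<\infty$. If $m\le n$ and $\|y_i\|\le1$, then
$$\mathbb E\Big\|\sum_{i=1}^m\sigma_iy_i\Big\|\le C_\sigma\sqrt{m/n}\;\tau_n.$$

*Proof.* A sum of $k$ independent signs has expected absolute value at least $\sqrt{k/3}$. Repeat each of $m$ vectors $k=\lfloor n/m\rfloor$ times and apply Jensen's inequality. This gives $\tau_n\ge\sqrt{k/3}\,\tau_m$, so
$$\tau_m\le\sqrt{6m/n}\,\tau_n\qquad(0\le m\le n).$$
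Now write $\sigma_i=\varepsilon_i\int_0^\infty\mathbf 1_{\{|\sigma_i|>s\}}\,ds$, with signs independent of the absolute values. Let $m(s)=\#\{i:|\sigma_i|>s\}$. The expectation in the lemma is at most
$$\int_0^\infty\mathbb E\,\tau_{m(s)}\,ds\le\sqrt{6m/n}\;\tau_n\int_0^\infty\mathbb P(|\sigma|>s)^{1/2}\,ds.$$
The last integral is finite by the moment assumption. ∎

**Proposition 10.** Let $h\ge1$, $n=2^h$ and $\Omega=\{-1,1\}^{\{0,1\}^h}$. If the maps $\Phi_v\colon\Omega\to X$ satisfy (H1) and (H2), then
$$\mathbb E\|\Phi_\emptyset(x)-\Phi_\emptyset(-x)\|\le CD\tau_n$$
with an absolute constant $C$.

*Proof.* For $v\ne\emptyset$, let $\zeta_v$ be independent random variables with density $\psi$ proportional to $(1-s^2)^3$ on $[-1,1]$. Put
$$\sigma_v=-\frac{\psi'(\zeta_v)}{\psi(\zeta_v)}=\frac{6\zeta_v}{1-\zeta_v^2},\qquad \alpha_v=2^{-(h-|v|)/4}.$$
The $\sigma_v$ are independent and symmetric, with finite third moment. The sum of the $\alpha_v$ along any branch is less than $7$.

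Write $v\preceq\ell$ if $v$ is a prefix of $\ell$. For a real vector $y$ indexed by the leaves, define random signs
$$\eta_\ell(y)=\operatorname{sign}\Big(y_\ell+\sum_{\emptyset\ne v\preceq\ell}\alpha_v\zeta_v\Big).$$
Fix $x\in\Omega$. For $\Psi\colon\Omega\to X$, put $\widetilde\Psi(y)=\mathbb E_\zeta\Psi(x\eta(y))$, with coordinatewise multiplication. This is a $C^1$ function of $y$, because the leaf variables have compactly supported $C^1$ densities.

Let $\partial_v=\sum_{\ell\succeq v}\partial/\partial y_\ell$. For $v\ne\emptyset$, adding $s$ to every $y_\ell$ below $v$ has the same effect as adding $s/\alpha_v$ to $\zeta_v$. Differentiating the density of $\zeta_v$ gives
$$\partial_v\widetilde\Psi(y)=\alpha_v^{-1}\,\mathbb E_\zeta\big[\sigma_v\Psi(x\eta(y))\big].\tag{6.1}$$

Since $\partial_v=\partial_{v0}+\partial_{v1}$, the telescoping that gave (3.2) now gives
$$\partial_\emptyset\widetilde\Phi_\emptyset=\sum_{|\ell|=h}\partial_\ell\widetilde\Phi_\ell+\sum_{v\ne\emptyset}\partial_v(\widetilde\Phi_{v^-}-\widetilde\Phi_v).$$
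In the first sum we may subtract from $\Phi_\ell$ its average over the coordinate $\ell$, because the transform of that average does not depend on $y_\ell$. By (H1) and (H2), we conclude that
$$\partial_\emptyset\widetilde\Phi_\emptyset=\sum_{v\ne\emptyset}\partial_v\widetilde\Psi_v,$$
where the functions $\Psi_v$ are bounded by $2D$ and do not depend on the fixed $x$.

Integrate along $y=t\mathbf 1$ for $-7\le t\le7$, and use (6.1):
$$\Phi_\emptyset(x)-\Phi_\emptyset(-x)=\int_{-7}^7\mathbb E_\zeta\sum_{v\ne\emptyset}\alpha_v^{-1}\sigma_v\Psi_v(x\eta(t\mathbf 1))\,dt.$$
Take norms and average over $x$. For fixed $t$ and $\zeta$, the vector $x\eta(t\mathbf 1)$ is uniform on $\Omega$. Applying Lemma 9 to each level of the tree gives
$$\mathbb E\|\Phi_\emptyset(x)-\Phi_\emptyset(-x)\|\le14\sum_{k=1}^h2^{(h-k)/4}\,\mathbb E_x\mathbb E_\zeta\Big\|\sum_{|v|=k}\sigma_v\Psi_v(x)\Big\|\le CD\tau_n\sum_{k=1}^h2^{-(h-k)/4}.$$
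The last sum is less than $7$. ∎

**Proof of Theorem 3.** Use the test set $Q(\{1,a\},h)$ and the maps $\Phi_v$ of Section 3, identifying $\{1,a\}$ with $\{-1,1\}$. Let $x,x'$ be independent and uniform. Condition on the set of coordinates where they agree, and on their values there.

Freezing these coordinates in every $\Phi_v$ preserves (H1) and (H2). On the remaining coordinates $x'=-x$. So Proposition 10 gives
$$\mathbb E\|f(\gamma(x))-f(\gamma(x'))\|\le C\tau_n.$$
The counting argument of Section 5 yields $\rho_f(cn)\le C\tau_n$. Choose $n=2^h$ with $r\le cn\le Cr$. Then $\tau_n\le\lceil n/r\rceil\tau_r\le C\tau_r$ by the triangle inequality. ∎

## 7. Property B

We use the standard calculus of diagrams; see [GS] or [AGS, Section 2]. Diagrams over $\mathcal P$, modulo dipoles, form a groupoid under concatenation $\circ$. The sum $+$ satisfies
$$(\Delta_1+\Delta_2)\circ(\Delta_1'+\Delta_2')=(\Delta_1\circ\Delta_1')+(\Delta_2\circ\Delta_2')$$
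whenever the right side is defined. We write $\varepsilon(u)$ for the trivial diagram on $u$, and allow $u$ to be empty. Let $[u]$ be the class of $u$ in the monoid presented by $\mathcal P$. A $(u,v)$-diagram exists exactly when $[u]=[v]$.

Let $G=\mathcal D(\mathcal P,w)$ be finitely generated and nontrivial. Let $\#(g)$ be the number of cells in the reduced diagram of $g$. Clearly $\#(g)\le C|g|$.

For the converse, we sweep through the diagram with a marker. Each move of the marker will contribute a group element from a fixed finite set. The sweep is the mirror image of the rightmost decomposition used in [AGS] for their universal group.

**Step 1: only finitely many classes occur.** In a diagram, all directed paths from the initial vertex to a given vertex have labels in the same class. This follows by induction on the number of cells, replacing the bottom path of the last cell by its top path. Call this class the *left class* of the vertex. Define the *right class* in the same way, using paths to the terminal vertex.

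Fix diagrams for a finite symmetric generating set of $G$. Let $\mathcal A$ be the finite set of left and right classes of their vertices.

Concatenation creates no new classes, and neither does removing a dipole. Indeed, we may choose a decomposition into atomic diagrams in which the two cells of the dipole are consecutive. Deleting these two factors leaves only intermediate words that were already present.

Thus, in every reduced diagram in $G$, all left and right classes lie in $\mathcal A$. These diagrams also use only the finitely many letters and relations that appear in the generators. Let $m$ bound the lengths of the sides of those relations.

**Step 2: connecting diagrams.** Choose a representative word in each class, and write $\bar u$ for the representative of $[u]$. For words $u,v$ and a letter $x$, choose the following diagrams, depending only on the displayed arguments:

- a $(\bar ux,\overline{ux})$-diagram $\mathsf A([u],x)$;
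- an $(x\bar v,\overline{xv})$-diagram $\mathsf B(x,[v])$;
- a $(\bar u\bar v,w)$-diagram $\mathsf C([u],[v])$, whenever $[uv]=[w]$.

Starting from the trivial diagram on the empty word, define a $(u,\bar u)$-diagram $L_u$ and a $(v,\bar v)$-diagram $R_v$ by
$$L_{ux}=(L_u+\varepsilon(x))\circ\mathsf A([u],x),\qquad R_{xv}=(\varepsilon(x)+R_v)\circ\mathsf B(x,[v]).$$
By induction on the length of a word $y$,
$$R_{yv}=(\varepsilon(y)+R_v)\circ\mathsf B(y,[v]),\tag{7.1}$$
where $\mathsf B(y,[v])$ is a diagram depending only on $y$ and $[v]$.

A *marked word* is a pair $(u,v)$ with $[uv]=[w]$. To it we attach the $(uv,w)$-diagram
$$\Theta(u,v)=(L_u+R_v)\circ\mathsf C([u],[v]).$$

**Step 3: moves and their values.** A *shift* replaces $(u,xv)$ by $(ux,v)$, where $x$ is a letter. Its *value* is
$$\Theta(u,xv)^{-1}\circ\Theta(ux,v)\in G.$$
The reverse shift has the inverse value. With $\Xi=L_u+\varepsilon(x)+R_v$, we have
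$$\Theta(u,xv)=\Xi\circ\big(\varepsilon(\bar u)+\mathsf B(x,[v])\big)\circ\mathsf C([u],[xv]),$$
$$\Theta(ux,v)=\Xi\circ\big(\mathsf A([u],x)+\varepsilon(\bar v)\big)\circ\mathsf C([ux],[v]).$$
The factor $\Xi$ cancels, so the value depends only on $([u],x,[v])$.

A *rewrite* by a cell $\pi$ with top label $y$ and bottom label $y'$ replaces $(u,yv)$ by $(u,y'v)$. Its value is
$$\Theta(u,yv)^{-1}\circ(\varepsilon(u)+\pi+\varepsilon(v))\circ\Theta(u,y'v).$$
Put $\mathsf C=\mathsf C([u],[yv])$. By (7.1), the value equals
$$\mathsf C^{-1}\circ\Big(\varepsilon(\bar u)+\big(\mathsf B(y,[v])^{-1}\circ(\pi+\varepsilon(\bar v))\circ\mathsf B(y',[v])\big)\Big)\circ\mathsf C.$$
So it depends only on $([u],\pi,[v])$.

Consequently, the moves with $[u],[v]\in\mathcal A$ that use the letters and relations of Step 1 take their values in one finite set $E\subset G$.

**Step 4: a sweep of linear length.** Let $\Delta$ be the reduced diagram of $g\ne1$, with $k=\#(g)$ cells. Decompose it into atomic diagrams, always taking the leftmost remaining cell whose top lies on the current path. Write the $i$th factor as $\varepsilon(u_i)+\pi_i+\varepsilon(v_i)$.

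We have
$$|u_{i+1}|\ge|u_i|-m.$$
Otherwise the top of $\pi_{i+1}$ would lie in the initial segment labelled $u_i$. That cell would then have been available at step $i$, to the left of $\pi_i$. Also $|u_k|\le|w|$.

The sequence $0,|u_1|,\dots,|u_k|,0$ therefore has total decrease at most $mk+|w|$. Its total increase equals its total decrease.

Start at the marked word $(\emptyset,w)$. Shift the marker to position $|u_1|$ and rewrite by $\pi_1$. Then shift to $|u_2|$ and rewrite by $\pi_2$, and so on. Finally, shift back to $(\emptyset,w)$. This takes at most $k+2(mk+|w|)$ moves.

Every word visited labels a directed path in $\Delta$ from the initial to the terminal vertex. By Step 1, the classes of all its prefixes and suffixes lie in $\mathcal A$. So every move has its value in $E$.

The product of these values telescopes to $\Theta_0^{-1}\circ\Delta\circ\Theta_0$, where $\Theta_0=\Theta(\emptyset,w)\in G$ is fixed. Therefore
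$$|g|\le2|\Theta_0|+\big((2m+1)k+2|w|\big)\max_{e\in E}|e|\le C\,\#(g).$$
This proves Theorem 4. ∎

## References

[ADS] G. Arzhantseva, C. Druţu, M. Sapir, *Compression functions of uniform embeddings of groups into Hilbert and Banach spaces*, J. Reine Angew. Math. 633 (2009).

[AGS] G. Arzhantseva, V. Guba, M. Sapir, *Metrics on diagram groups and uniform embeddings in a Hilbert space*, Comment. Math. Helv. 81 (2006).

[Bi] J.-C. Birget, *The groups of Richard Thompson and complexity*, Internat. J. Algebra Comput. 14 (2004).

[Bu] J. Burillo, *Quasi-isometrically embedded subgroups of Thompson's group F*, J. Algebra 212 (1999).

[BCS] J. Burillo, S. Cleary, M. Stein, *Metrics and embeddings of generalizations of Thompson's group F*, Trans. Amer. Math. Soc. 353 (2001).

[BCST] J. Burillo, S. Cleary, M. Stein, J. Taback, *Combinatorial and metric properties of Thompson's group T*, Trans. Amer. Math. Soc. 361 (2009).

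[Bk] D. Burkholder, *Martingale transforms*, Ann. Math. Statist. 37 (1966).

[Ca] P. Caputo, *On the spectral gap of the Kac walk and other binary collision processes*, ALEA 4 (2008).

[CTV] Y. de Cornulier, R. Tessera, A. Valette, *Isometric group actions on Hilbert spaces: growth of cocycles*, Geom. Funct. Anal. 17 (2007).

[DS] P. Diaconis, M. Shahshahani, *Generating a random permutation with random transpositions*, Z. Wahrsch. Verw. Gebiete 57 (1981).

[Fa] D. Farley, *Proper isometric actions of Thompson's groups on Hilbert space*, Int. Math. Res. Not. (2003).

[Ge] A. Genevois, *Hyperplanes of Squier's cube complexes*, arXiv:1507.01667.

[GoS] G. Golan-Polak, M. Sapir, *On closed subgroups of the R. Thompson group F*, arXiv:2105.00531.

[GS] V. Guba, M. Sapir, *Diagram groups*, Mem. Amer. Math. Soc. 130 (1997).

[GK] E. Guentner, J. Kaminker, *Exactness and uniform embeddability of discrete groups*, J. London Math. Soc. 70 (2004).

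[IVV] P. Ivanisvili, R. van Handel, A. Volberg, *Rademacher type and Enflo type coincide*, Ann. of Math. 192 (2020).

[KL] S. Kim, Y. Lodha, *A note on the proof of nonamenability of F*, arXiv:2610.18360.

[NP] A. Naor, Y. Peres, *$L_p$ compression, traveling salesmen, and stable walks*, Duke Math. J. 157 (2011).

[O] OpenAI, *Thompson's group F is nonamenable*, preprint, September 2026.

[PR] Y. Peres, D. Revelle, *Mixing times for random walks on finite lamplighter groups*, Electron. J. Probab. 9 (2004).

[Sc] I. J. Schoenberg, *Metric spaces and positive definite functions*, Trans. Amer. Math. Soc. 44 (1938).
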